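\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\nabs}[1]{\Vert#1\Vert_{\mathrm{abs}}}
\newcommand{\ip}[1]{\langle#1\rangle}

\title{Smoothing with a Learned Operator\\ for Nonsmooth Composite Convex Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smoothing methods solve nonsmooth composite convex problems with a linear operator $A$ at the rate $\Oc(\norm{A}/k)$, where $k$ counts products with $A$ and $A^\top$.
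We give a randomized method with the rate $\tilde{\Oc}(\norm{\,|A|\,}/k^{3/2})$, where $|A|$ is the matrix of absolute values of the entries.
For every entrywise nonnegative operator, this lowers the number of products from $\Oc(1/\varepsilon)$ to $\tilde{\Oc}(\varepsilon^{-2/3})$, without assumptions on the rank, the sparsity or the two convex terms.
We prove that the exponent $2/3$ is optimal, and that deterministic methods need $\Omega(1/\varepsilon)$ products on the same class.
The main tool is a recovery theorem: every matrix can be learned to spectral error $s\norm{\,|A|\,}$ from $\tilde{\Oc}(1/s^2)$ random products.
We also treat box constraints, strongly convex problems, linear systems and constrained convex programs.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the composite convex problem
\begin{equation}\label{eq:P}
F^\star:=\min_{x\in\R^p}\big\{F(x):=f(x)+g(x)\big\},\qquad
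f(x):=\max_{u\in\Uc}\big\{\ip{x,Au}-\varphi(u)\big\}.
\end{equation}
The functions $g$ and $\varphi$ are proper, closed and convex, and their proximal operators are available.
The indicator of $\Uc$ is included in $\varphi$, so that $\Uc=\mathrm{dom}\,\varphi$.
The operator $A\in\R^{p\times n}$ is a black box: one \emph{call} at a pair $(x,u)$ returns $(Au,A^\top x)$.
Given a starting pair $(x^0,u^0)$ and a minimizer $x^\star$, put
\[
R_0:=\norm{x^0-x^\star},\qquad D_{\Uc}:=\sup_{u\in\Uc}\tfrac12\norm{u-u^0}^2 .
\]
We ask how small $F-F^\star$ can be made with $k$ calls.

Nesterov's smoothing technique \cite{Nes05} gives the error $\Oc(\norm{A}R_0\sqrt{D_{\Uc}}/k)$, as do the primal-dual methods of \cite{CP11,Nem04}.
Tran-Dinh \cite{TD17} obtained this rate with a smoothness parameter that decreases along the iterations.
For arbitrary operators the rate cannot be improved.
See \cite{Nem92,OX21} for deterministic lower bounds, and \cite{BHSW20,DEM26} for randomized lower bounds on linear systems.

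Faster rates have recently been found for operators with few large singular values.
Karmarkar, O'Carroll and Sidford \cite{KOS25} build a low-rank model of $A$ while solving the problem.
In the Euclidean setting they obtain a rate of order $\norm{A}_F/k^{3/2}$.
In \cite{KOS26} they solve zero-sum games with bounded payoffs in $\tilde{\Oc}(\varepsilon^{-2/3})$ calls.
This matches a lower bound of Kornowski and Shamir \cite{KS25}, and Wu and Fang \cite{WF26} give randomized lower bounds for these games.

The Frobenius norm is of little help for blurring kernels, transition matrices or difference operators.
They have many large singular values, and $\norm{A}_F/\norm{A}$ typically grows as a power of the dimension.
On the other hand, their entries show little cancellation: the \emph{absolute norm}
\[
\nabs{A}:=\norm{\,|A|\,},\qquad \norm{A}\le\nabs{A}\le\norm{A}_F,
\]
equals $\norm{A}$ or is close to it.
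Existing evidence suggests that this property is of no use.
Diakonikolas and Kornowski \cite{DK26} proved that the deterministic complexity of packing and covering programs, whose matrices are nonnegative, is $1/\varepsilon$ up to logarithms.
We show that for \eqref{eq:P} it is indeed of no use to deterministic methods, but that it gives randomized methods a polynomial advantage.

\paragraph{Our approach:}
We spend half of the calls on a model $M$ with $\norm{A-M}=\tilde{\Oc}(\nabs{A}/\sqrt{k})$.
We then smooth the problem defined by $M$, and use the other calls to correct for $A-M$.
The correction converges at the rate $\norm{A-M}/k$.

The difficulty lies in finding $M$.
If entries can be read, independent sampling of entries gives such a model \cite{AM07,CJST20}.
Products do not provide independent samples, because a query treats all rows in the same way.
Known recovery methods rely on a prescribed hierarchy or sparsity pattern \cite{ACKHMM24,LLY11}, or on low rank.

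We alternate two operations: subtracting the large entries, and discarding a random half of the columns.
After the subtraction all columns are short, so the discarded columns are nearly linear combinations of the retained ones.
After the halving each row has less mass, so smaller entries become visible.
The coefficients of the linear combinations are found by running the same process on the transpose.

The ingredients come from the literature on sketching.
They are stable sketches \cite{Ind06}, hashing for large entries \cite{CM05}, nested subsampling \cite{IW05}, and repeated halving with ridge leverage scores \cite{CLMMPS15,CMM17}.
The split into a model and a residual follows \cite{KOS25}.
The correction loop is a hybrid proximal extragradient scheme \cite{MS10}, in the spirit of sliding \cite{LO21}.

\paragraph{Our contributions:}
Here $\tilde{\Oc}$ and $\tilde\Theta$ hide powers of logarithms of the dimension and of the inverse failure probability.
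\begin{itemize}
\item[(a)] We learn any matrix to spectral error $\Oc(s\nabs{A})$ with $\tilde{\Oc}(1/s^2)$ calls (Theorem~\ref{th:model}).
\item[(b)] We solve \eqref{eq:P} with error $\tilde{\Oc}(\nabs{A}R_0\sqrt{D_{\Uc}}/k^{3/2})$ (Theorem~\ref{th:main}).
Thus the Frobenius norm in the best previous bound of this order is replaced by the absolute norm.
\item[(c)] We obtain the same gain for several special cases and for constrained problems.
\item[(d)] We prove matching lower bounds (Theorem~\ref{th:lower}).
\end{itemize}
The worst-case errors for $\norm{A},R_0,D_{\Uc}\le1$ are as follows.
\begin{center}
\begin{tabular}{lcc}\toprule
Operators & Deterministic methods & Randomized methods\\\midrule
arbitrary & $\Theta(k^{-1})$ & $\Theta(k^{-1})$\\
entrywise nonnegative & $\Theta(k^{-1})$ & $\tilde\Theta(k^{-3/2})$\\\bottomrule
\end{tabular}
\end{center}
These statements count calls, in exact arithmetic.
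The remaining work is polynomial but can be large, and we have not optimized the logarithmic factors.
The results do not cover the simplex geometry of \cite{DK26}.

\paragraph{Paper organization:}
Section~\ref{sec:model} constructs the model.
Section~\ref{sec:alg} gives the optimization method and its rate.
Sections~\ref{sec:special} and~\ref{sec:constr} contain the applications, and Section~\ref{sec:lower} the lower bounds.
The proofs of the lemmas are in the appendix.

\paragraph{Notation and terminology:}
The norm $\norm{\cdot}$ is Euclidean for vectors and spectral for matrices.
Absolute values and the relation $\le$ are entrywise, $\preceq$ is the semidefinite order, and $\norm{Y}_{\max}:=\max_{ij}|Y_{ij}|$.
A matrix is \emph{$(r,c)$-bounded} if its rows have $\ell_1$-norm at most $r$ and its columns have $\ell_1$-norm at most $c$.
A \emph{halving matrix} is diagonal, with independent entries equal to $0$ or $\sqrt2$ with probability $1/2$ each.
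We assume $A\neq0$, fix a failure probability $\delta\in(0,1)$, and set
\[
N:=p+n,\qquad \ell:=\lceil 8\ln(80N/\delta)\rceil,\qquad \rho:=(1-1/\ell)^{-1/2}.
\]
Then
\begin{equation}\label{eq:ell}
\rho^{\ell}\le2,\qquad \ell\le 80N/\delta,\qquad e^{-\ell/2}\le(80N/\delta)^{-4}.
\end{equation}
All constants in $\Oc(\cdot)$ are absolute.

\section{Learning the operator via peeling and halving}\label{sec:model}

We first reduce to a $(1,1)$-bounded matrix.
Let $\Ab:=\left[\begin{smallmatrix}0&A\\A^\top&0\end{smallmatrix}\right]$.
A product with $\Ab$ is one call.
The next lemma is proved in Appendix~\ref{ap:balance}.

\begin{lemma}\label{le:balance}
With $\Oc(\ell^2)$ calls we can compute a number $\bar\beta$ and a matrix $V\in\R^{m\times N}$ such that, with probability at least $1-\delta/2$,
\[
12\nabs{A}\le\bar\beta\le72\nabs{A},\qquad m\le5N,\qquad V^\top V=I,
\]
and $B:=\bar\beta^{-1}V\Ab V^\top$ is $(1,1)$-bounded.
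\end{lemma}

Fix an integer $K\ge3\ell$.
For $Y\in\R^{m\times m}$ and $r>0$, the procedure $\textsc{Peel}(Y,r)$ starts from $Y_0:=Y$.
For $a=0,\dots,\ell-1$, it sets $t_a:=2^{-a/2}r/K$ and performs three steps.
\begin{enumerate}
\item Draw $4\ell+1$ independent uniformly random maps $h:\{1,\dots,m\}\to\{1,\dots,16K\}$.
For each map, multiply $Y_a$ by the indicator vectors of its $16K$ classes.
Let $\hat y_{ij}$ be the median, over the maps, of $\sum_{j':\,h(j')=h(j)}(Y_a)_{ij'}$.
\item Define the \emph{heavy part} $(H_a)_{ij}:=\mathrm{sign}(\hat y_{ij})\max\{|\hat y_{ij}|-t_a/2,\,0\}$ and the \emph{tail} $T_a:=Y_a-H_a$.
\item Draw a new halving matrix $P_a$ and set $Y_{a+1}:=T_aP_a$.
\end{enumerate}
The matrices $H_a$ and $P_a$ are known explicitly, whereas $Y_a$ and $T_a$ are not.
However, $Y_a$ and $T_a$ differ from $YP_0\cdots P_{a-1}$ by known matrices.
So a product with either of them, or with its transpose, costs one product with $Y$ or $Y^\top$.
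The whole procedure costs $\Oc(\ell^2K)$ products with $Y$.
Its guarantee is proved in Appendix~\ref{ap:peel}.

\begin{lemma}\label{le:peel}
Let $Y$ be $(r,c)$-bounded.
Except with probability $3\ell m^2e^{-\ell/2}$, we have $Y_\ell=0$ and, for all $a<\ell$:
\begin{itemize}
\item[\rm(a)] $|H_a|+|T_a|=|Y_a|\le2^{a/2}|Y|$;
\item[\rm(b)] $Y_a$ is $(2^{1-a/2}r,\,2^{a/2}c)$-bounded;
\item[\rm(c)] $\norm{T_a}_{\max}\le t_a$.
\end{itemize}
\end{lemma}

Errors in the estimates $\hat y_{ij}$ are not lost: they remain in the tail and pass to the next level.
More precisely, take any $W_0,\dots,W_{\ell-1}\in\R^{m\times m}$, and put $Z_0:=I$ and $Z_{a+1}:=W_aZ_a$.
Then $Y_aZ_a-Y_{a+1}Z_{a+1}=H_aZ_a+(T_a-T_aP_aW_a)Z_a$.
If $Y_\ell=0$, summation gives
\begin{equation}\label{eq:tele}
Y-\sum_{a<\ell}H_aZ_a=\sum_{a<\ell}(T_a-T_aP_aW_a)Z_a .
\end{equation}
We therefore need matrices $W_a$ that rebuild $T_a$ from its retained columns.
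Their norms must be close to $1$, since $\ell$ of them are multiplied.
The following lemma, proved in Appendix~\ref{ap:half}, provides them.

\begin{lemma}\label{le:half}
Let the columns of $X\in\R^{d\times m}$ have squared norms at most $\nu>0$, and let $P$ be an independent halving matrix.
Define
\[
W=W(X,P,\nu):=PX^\top\big(XP^2X^\top+\nu\ell^3I\big)^{-1}X .
\]
Except with probability $de^{-\ell/2}$, we have $\norm{W}\le\rho$ and $\norm{X-XPW}\le\rho\sqrt{\nu\ell^3}$.
\end{lemma}

We cannot compute $W(T_a,P_a,\nu)$, because $T_a$ is unknown.
Its existence nevertheless shows that the heavy parts nearly span the columns of $Y$.
This is the content of the next lemma, proved in Appendix~\ref{ap:range}.
Put $\tau:=\sqrt{2\ell^5/K}$.

\begin{lemma}\label{le:range}
Let $Y$ be $(r,2/r)$-bounded with $\norm{Y}_{\max}\le1/(rK)$.
Let $S:=[H_0,\dots,H_{\ell-1}]\in\R^{m\times\ell m}$ collect the heavy parts produced by $\textsc{Peel}(Y,r)$.
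Except with probability $4\ell m^2e^{-\ell/2}$, the rows of $S$ have squared norms at most $2\ell/K$, and there is a matrix $Z$ with
\[
\norm{Z}\le2\sqrt\ell,\qquad\norm{Y-SZ}\le2\tau .
\]
\end{lemma}

Applied to $Y=T_a^\top$, this lemma gives a known matrix that can replace $T_a$ in Lemma~\ref{le:half}.
This leads to the following algorithm.

\begin{algo}[Learning the operator]\label{alg:model}
The input is an accuracy $s\in(0,1]$.
\begin{enumerate}
\item Compute $\bar\beta$ and $V$ by Lemma~\ref{le:balance}. Set $K:=\lceil1200\,\ell^7/s^2\rceil$.
\item Run $\textsc{Peel}(B,1)$, which defines $H_a$, $T_a$ and $P_a$ for $a<\ell$.
\item For each $a<\ell$, run $\textsc{Peel}(T_a^\top,2^{a/2})$ with new random choices.
Let $S_a$ collect its heavy parts, and set $W_a:=W(S_a^\top,P_a,2\ell/K)$.
\item Form $\hat B:=\sum_{a<\ell}H_aW_{a-1}\cdots W_0$.
Return the upper right $p\times n$ block $M$ of $\bar\beta V^\top\hat BV$, and $\sigma:=s\bar\beta$.
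\end{enumerate}
\end{algo}

\begin{theorem}\label{th:model}
Algorithm~\ref{alg:model} makes $\Oc(\ell^{10}/s^2)$ calls.
With probability at least $1-\delta$,
\begin{equation}\label{eq:model}
\norm{A-M}\le\sigma\qquad\text{and}\qquad12s\nabs{A}\le\sigma\le72s\nabs{A}.
\end{equation}
\end{theorem}

\begin{proof}
There are $\ell+1$ runs of \textsc{Peel}, so the number of calls is $\Oc(\ell^3K)=\Oc(\ell^{10}/s^2)$.
We condition on the success of Lemma~\ref{le:balance}.

Suppose that the conclusions of Lemma~\ref{le:peel} hold at level $a$ of Step~2, and put $r:=2^{a/2}$.
Then $T_a$ is $(2/r,r)$-bounded and $\norm{T_a}_{\max}\le1/(rK)$.
So Lemma~\ref{le:range} applies to $T_a^\top$.
When it succeeds, the columns of $S_a^\top$ have squared norms at most $2\ell/K$, and
\[
T_a=Z^\top S_a^\top+\Delta,\qquad\norm{Z}\le2\sqrt\ell,\qquad\norm{\Delta}\le2\tau
\]
for some matrices $Z$ and $\Delta$.

The matrix $S_a$ depends only on $T_a$ and on the random choices of its own run.
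It is therefore independent of $P_a$, and Lemma~\ref{le:half} applies conditionally on $S_a$, with $d=\ell m$.
When it succeeds,
\[
\norm{W_a}\le\rho,\qquad\norm{S_a^\top-S_a^\top P_aW_a}\le\rho\sqrt{2\ell^4/K}\le2\tau/\sqrt\ell .
\]
Since $\norm{I-P_aW_a}\le1+2\sqrt2$, we obtain
\[
\norm{T_a-T_aP_aW_a}\le\norm{Z}\,\norm{S_a^\top-S_a^\top P_aW_a}+\norm{\Delta}\,\norm{I-P_aW_a}\le(6+4\sqrt2)\tau\le12\tau .
\]
Now use \eqref{eq:tele} with $Y=B$ and $\norm{Z_a}\le\rho^a\le2$.
It gives
\[
\norm{B-\hat B}\le24\ell\tau=24\sqrt{2\ell^7/K}\le s .
\]
As $\Ab=\bar\beta V^\top BV$ and $\norm{V}=1$, this proves \eqref{eq:model}.

The failure probabilities in Steps~2 and~3 add up to at most
\[
(3\ell m^2+4\ell^2m^2+\ell^2m)\,e^{-\ell/2}\le8\ell^2m^2e^{-\ell/2}\le\delta/2,
\]
by \eqref{eq:ell} and $m\le5N$.
Lemma~\ref{le:balance} contributes another $\delta/2$.
\end{proof}

\begin{remark}
The query vectors in Steps~2 and~3 do not depend on the answers received in these steps.
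If $A$ is known to be $(1,1)$-bounded, for example a doubly stochastic matrix, we may take $V=I$ and $\bar\beta=1$.
Then $\norm{A-M}\le s$ is obtained from a single batch of products.
\end{remark}

\section{The model-based smoothing algorithm and its convergence}\label{sec:alg}

For $z=(x,u)$ and a matrix $G\in\R^{p\times n}$, define
\[
\Lc(x,u):=g(x)+\ip{x,Au}-\varphi(u),\qquad\Psi(z):=g(x)+\varphi(u),\qquad Q_Gz:=(Gu,-G^\top x).
\]
The map $Q_G$ is skew-symmetric and has norm $\norm{G}$.
The method has a weight $\omega>0$, which plays the role of the initial smoothness parameter in \cite{TD17}.
It works in the variables $(x/\sqrt\omega,\sqrt\omega\,u)$.
This change preserves $\ip{x,Au}$ and only rescales the proximal operators, so we describe the steps for $\omega=1$.

Let $E:=A-M$.
At a point $z^t=(x^t,u^t)$ we consider
\begin{equation}\label{eq:sub}
\min_x\max_u\ \big\{g(x)+\ip{x,Mu}-\varphi(u)+\ip{x,Eu^t}+\ip{x^t,Eu}+\sigma\norm{x-x^t}^2-\sigma\norm{u-u^t}^2\big\}.
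\end{equation}
The inner maximum is Nesterov's smoothing of the model, with prox-center $u^t$ and with linear corrections.
One call at $z^t$ determines \eqref{eq:sub} completely.
We accept $w$ as an approximate solution if, for some $\xi\in\partial\Psi(w)$,
\begin{equation}\label{eq:test}
\norm{\xi+Q_Mw+Q_Ez^t+2\sigma(w-z^t)}\le\sigma\norm{w-z^t}.
\end{equation}

\begin{algo}[Model-based smoothing]\label{alg:main}
The inputs are $z^0=(x^0,u^0)$, $\omega>0$, $s\in(0,1]$ and an integer $q\ge1$.
\begin{enumerate}
\item Compute $M$ and $\sigma$ by Algorithm~\ref{alg:model}.
\item For $t=0,\dots,q-1$:
\begin{enumerate}
\item make a call at $z^t$, and find a pair $(w^t,\xi^t)$ satisfying \eqref{eq:test};
\item make a call at $w^t$, and set $z^{t+1}:=z^t-(\xi^t+Q_Aw^t)/(2\sigma)$.
\end{enumerate}
\item Return $(\bar x,\bar u):=\frac1q\sum_{t<q}w^t$.
\end{enumerate}
\end{algo}

The next lemma is proved in Appendix~\ref{ap:gap}.

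\begin{lemma}\label{le:gap}
Suppose that \eqref{eq:model} holds.
Each pair $(w^t,\xi^t)$ can be found with $\Oc(s^{-1}\ln(2/s))$ proximal steps and products with $M$ and $M^\top$, and no further calls.
For all $x\in\mathrm{dom}\,g$ and $u\in\Uc$,
\begin{equation}\label{eq:gap}
\Lc(\bar x,u)-\Lc(x,\bar u)\le\frac{\sigma}{q}\Big(\frac{\norm{x-x^0}^2}{\omega}+\omega\norm{u-u^0}^2\Big).
\end{equation}
\end{lemma}

Let $C_0\ge2$ be an absolute constant such that Algorithm~\ref{alg:model} makes at most $C_0\ell^{10}/s^2$ calls.

\begin{theorem}\label{th:main}
Let $k\ge2C_0\ell^{10}$.
Run Algorithm~\ref{alg:main} with $s:=\sqrt{2C_0\ell^{10}/k}$ and $q:=\lfloor k/4\rfloor$.
It makes at most $k$ calls, and with probability at least $1-\delta$,
\begin{equation}\label{eq:rate}
F(\bar x)-F^\star=\Oc\Big(\frac{\ell^5\nabs{A}}{k^{3/2}}\Big(\frac{R_0^2}{\omega}+2\omega D_{\Uc}\Big)\Big).
\end{equation}
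For $\omega:=R_0/\sqrt{2D_{\Uc}}$ this is $\Oc\big(\ell^5\nabs{A}R_0\sqrt{D_{\Uc}}/k^{3/2}\big)$.
In that case, the number of calls needed for $F(\bar x)-F^\star\le\varepsilon$ is
\[
\Oc\Big(\ell^{10}+\ell^{10/3}\Big(\frac{\nabs{A}R_0\sqrt{D_{\Uc}}}{\varepsilon}\Big)^{2/3}\Big).
\]
\end{theorem}

\begin{proof}
Step~1 makes at most $k/2$ calls, and Step~2 makes $2q\le k/2$ calls.
Take $x=x^\star$ in \eqref{eq:gap} and maximize over $u\in\Uc$.
Since $\Lc(x^\star,\bar u)\le F^\star$,
\begin{equation}\label{eq:primal}
F(\bar x)-F^\star\le\frac\sigma q\Big(\frac{R_0^2}{\omega}+2\omega D_{\Uc}\Big).
\end{equation}
By Theorem~\ref{th:model}, $\sigma/q=\Oc(\ell^5\nabs{A}/k^{3/2})$.
This gives \eqref{eq:rate}, and the other claims follow by substitution.
\end{proof}

\begin{remark}
The method needs no estimate of $\norm{A}$ or $\nabs{A}$.
As in \cite{TD17}, every $\omega$ gives the full rate, and the best constant requires the ratio $R_0/\sqrt{D_{\Uc}}$.
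Upper bounds may replace $R_0$ and $D_{\Uc}$ throughout.
The horizon can be removed by running the method with budgets $2^j$ and failure probabilities $\delta/(j+1)^2$, $j\ge1$.
The total number of proximal steps is $\Oc(\ell^{-5}k^{3/2}\ln k)$.
For $A\ge0$, this is within logarithmic factors of the number that classical smoothing uses to guarantee the same accuracy.
\end{remark}

\section{Consequences for special structures}\label{sec:special}

\subsection{Nonnegative and sparse operators}
Consider $\min_x\{h(A^\top x)+g(x)\}$, where $h$ is convex and $L_h$-Lipschitz.
This is \eqref{eq:P} with $\varphi=h^*$, $u^0=0$ and $D_{\Uc}\le L_h^2/2$.
For $A\ge0$, Theorem~\ref{th:main} gives the error
\[
\Oc\big(\ell^5\norm{A}L_hR_0/k^{3/2}\big).
\]
This covers the $\ell_1$-loss LASSO, the square-root LASSO and the deblurring problems of \cite{TD17}, whenever the design or the kernel is nonnegative.

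For signed operators, the Cauchy--Schwarz inequality gives two useful bounds.
If $A$ is $(r,c)$-bounded, then $\nabs{A}\le\sqrt{rc}$.
If each row has at most $d$ nonzero entries, then $\nabs{A}\le\sqrt d\,\norm{A}$.

\subsection{Separable problems on boxes}
Let $g$ and $\varphi$ be separable, with domains in $[-1,1]^p$ and $[-1,1]^n$, and put $\Sigma:=\sum_{ij}|A_{ij}|$.
Coordinates belonging to zero rows or columns decouple and can be removed.
Twice the estimator \eqref{eq:cauchy} below gives, with high probability, vectors $r$ and $c$ with
\[
|A|\one\le r\le4|A|\one,\qquad|A|^\top\one\le c\le4|A|^\top\one .
\]
In the variables $\sqrt{r_i}\,x_i$ and $\sqrt{c_j}\,u_j$, the operator has absolute norm at most $1$, by the Cauchy--Schwarz inequality.
Starting from the origin, we have $R_0^2\le4\Sigma$ and $2D_{\Uc}\le4\Sigma$.
So $\omega=1$ gives the error $\Oc(\ell^5\Sigma/k^{3/2})$.
Classical smoothing in the same variables gives $\Oc(\Sigma/k)$.

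\subsection{Strongly convex problems and linear systems}
One model can be reused over many restarts.

\begin{corollary}\label{co:linear}
Let $\varepsilon\in(0,1/2]$.
Each task below can be solved, with probability at least $1-\delta$, with
\[
\Oc\big(\ell^{10}+\ln(1/\varepsilon)+\ell^{10/3}(\kappa\ln(1/\varepsilon))^{2/3}\big)\quad\text{calls}.
\]
\begin{itemize}
\item[\rm(a)] The functions $g$ and $\varphi$ are strongly convex with known parameters $\mu_g,\mu_\varphi>0$, and $\kappa:=\nabs{A}/\sqrt{\mu_g\mu_\varphi}$.
The task is to reduce the distance to the saddle point of $\Lc$ by the factor $\varepsilon$, in the norm $(\mu_g\norm{x}^2+\mu_\varphi\norm{u}^2)^{1/2}$.
\item[\rm(b)] The matrix $A$ is invertible, a bound $\vartheta\ge\norm{A^{-1}}$ is known, and $\kappa:=\vartheta\nabs{A}$.
The task is to find $x$ with $\norm{A^\top x-b}\le\varepsilon\norm{b}$.
\end{itemize}
\end{corollary}

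\begin{proof}
For (a), take $\omega:=\sqrt{\mu_\varphi/\mu_g}$.
In the rescaled variables both functions are $\mu$-strongly convex, where $\mu:=\sqrt{\mu_g\mu_\varphi}$.
At the saddle point $z^\star$, inequality \eqref{eq:gap} gives
\[
\tfrac\mu2\norm{(\bar x,\bar u)-z^\star}^2\le\tfrac\sigma q\norm{z^0-z^\star}^2 .
\]
So $q=\lceil8\sigma/\mu\rceil$ steps halve the distance.

For (b), let $g=0$ and $u^0=0$, and let $\varphi(u)=\ip{b,u}$ on the unit ball.
Then $F(x)=\norm{A^\top x-b}$ and $R_0\le\vartheta F(x^0)$.
With $\omega:=\vartheta F(x^0)$, inequality \eqref{eq:primal} gives $F(\bar x)\le2\sigma\vartheta F(x^0)/q$.
So $q=\lceil4\sigma\vartheta\rceil$ steps halve the residual.
We start from $x^0=0$.

In both cases, $j:=\lceil\log_2(1/\varepsilon)\rceil$ restarts cost $\Oc(\ell^{10}/s^2+(1+s\kappa)j)$ calls in total.
Choose $s$ of order $\min\{1,(\ell^{10}/(\kappa j))^{1/3}\}$.
This is possible because Lemma~\ref{le:balance} determines $\kappa$ up to a constant factor.
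\end{proof}

For $A\ge0$ and $\vartheta=\norm{A^{-1}}$, the number $\kappa$ in (b) is the usual condition number.
General linear systems require $\Omega(\kappa\ln(1/\varepsilon))$ products, even for randomized methods \cite{DEM26}.

\section{Application to constrained convex programs}\label{sec:constr}

Let $\Kc\subseteq\R^p$ be nonempty, closed and convex, and consider
\begin{equation}\label{eq:constr}
\varphi^\star:=\min_{u\in\Uc}\{\varphi(u):b-Au\in\Kc\}.
\end{equation}
Its dual is \eqref{eq:P} with $g(x):=\sup_{y\in\Kc}\ip{x,y}-\ip{b,x}$.
We assume that $\Lc$ has a saddle point $(x^\star,u^\star)$, so that $\Lc(x^\star,u^\star)=-\varphi^\star$.
The set $\Uc$ may be unbounded.

\begin{theorem}\label{th:constr}
Let $\varrho\ge2\norm{x^\star}$ and $r\ge\norm{u^0-u^\star}$ be positive.
Run Algorithm~\ref{alg:main} as in Theorem~\ref{th:main}, with $x^0=0$ and $\omega=\varrho/r$.
With probability at least $1-\delta$,
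\[
|\varphi(\bar u)-\varphi^\star|=\Oc\Big(\frac{\ell^5\nabs{A}\varrho r}{k^{3/2}}\Big),\qquad
\mathrm{dist}(b-A\bar u,\Kc)=\Oc\Big(\frac{\ell^5\nabs{A}r}{k^{3/2}}\Big).
\]
\end{theorem}

\begin{proof}
Put $d:=\mathrm{dist}(b-A\bar u,\Kc)$ and $\Delta:=2\sigma\varrho r/q$.
In \eqref{eq:gap}, take $u=u^\star$ and maximize over $\norm{x}\le\varrho$.
Since $\Lc(\bar x,u^\star)\ge-\varphi^\star$, we get $\varphi(\bar u)-\varphi^\star+\varrho d\le\Delta$.
The inequality $\Lc(x^\star,\bar u)\le-\varphi^\star$ gives $\varphi(\bar u)-\varphi^\star\ge-\norm{x^\star}d\ge-\varrho d/2$.
Hence $d\le2\Delta/\varrho$ and $|\varphi(\bar u)-\varphi^\star|\le\Delta$.
Finally, $\sigma/q=\Oc(\ell^5\nabs{A}/k^{3/2})$.
\end{proof}

\section{Lower complexity bounds}\label{sec:lower}

In this section a method knows $g$ and $\varphi$ completely and may do unlimited computation.
It makes at most $k\ge1$ calls and returns a point $\hat x$.

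\begin{theorem}\label{th:lower}
There is an absolute constant $c>0$ with the following property.
For all $\alpha,\beta,R,D>0$, the instances below can be chosen with $\norm{A}\le\alpha$, $R_0\le R$ and $D_{\Uc}\le D$.
\begin{itemize}
\item[\rm(a)] For every deterministic method there is an instance with $A\ge0$ and $N=\Oc(k^2)$ on which
\[
F(\hat x)-F^\star\ge\frac{\alpha R\sqrt D}{8(k+1)} .
\]
\item[\rm(b)] For every randomized method there is an instance with $A\ge0$ and $N=\Oc(k)$ on which, with probability at least $3/4$,
\[
F(\hat x)-F^\star\ge\frac{c\,\alpha R\sqrt D}{k^{3/2}\sqrt{\ln(k+1)}} .
\]
\item[\rm(c)] For every randomized method there is an instance with $\nabs{A}\le\beta$ and $N=\Oc(k)$ on which, with probability at least $3/4$,
\[
F(\hat x)-F^\star\ge c\,R\sqrt D\,\min\{\alpha/k,\ \beta/k^{3/2}\}.
\]
\end{itemize}
\end{theorem}

Part (c) shows that the better of Theorem~\ref{th:main} and classical smoothing is optimal, up to logarithms, for every ratio of the two norms.
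Together with \eqref{eq:primal}, parts (a) and (b) also show that Theorem~\ref{th:model} needs both its randomness and its exponent $2$.

Part (a) adapts the block construction of \cite{DK26}, which builds on \cite{KS25,Nem92}.
Parts (b) and (c) use the following lemma, proved in Appendix~\ref{ap:gauss}.
The use of a square Gaussian matrix as a hard instance is inspired by \cite{BHSW20}.

\begin{lemma}\label{le:gauss}
Let $d:=50(k+1)$, let $G\in\R^{d\times d}$ have independent standard Gaussian entries, and let $b$ be the first coordinate vector.
Suppose that a randomized method makes at most $k$ products with $G$ and $k$ with $G^\top$, and returns $\hat x$.
Then $\norm{G\hat x-b}\ge1/(20\sqrt d)$ with probability at least $0.85$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
All instances have $g=0$, $x^0=0$, $u^0=0$ and $F(x)=\norm{Gx-b}$.
Rescaling $G$, $b$ and $\Uc$ adjusts $\norm{A}$, $R_0$ and $\sqrt{D_{\Uc}}$ independently, and multiplies the error by the product of the three factors.
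So it suffices to treat one normalization.

For (c) we use $A=G^\top$, and $\varphi(u)=\ip{b,u}$ on the unit ball.
For (a) and (b) we have $|G|\le\Theta$, with $\Theta$ fixed in advance, and we use
\begin{equation}\label{eq:lift}
A:=[\,G^\top+\Theta^\top,\ \Theta^\top\,]\ge0,\qquad\Uc:=\{(v,-v):\norm{v}\le1\},\qquad\varphi(v,-v):=\ip{b,v}.
\end{equation}
Then $D_{\Uc}=1$ and $\norm{A}\le\norm{G}+\sqrt2\norm{\Theta}$.
A call to $A$ can be simulated by one product with $G$ and one with $G^\top$.

(a) Split the rows and the columns of $G$ into $k+1$ blocks of size $d:=2(k+1)$.
Every subspace of $\R^d$ of codimension at most $k+1$ contains a unit vector with entries bounded by $\sqrt{2/d}$.
Indeed, a vertex of its intersection with $[-1,1]^d$ has at least $d/2$ entries equal to $\pm1$, and we normalize it.
We choose such unit vectors $v_t$ and $w_t$, supported on the $t$-th row block and the $t$-th column block respectively, and put
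\[
G:=\sum_{t=1}^{k+1}(v_t-v_{t+1})w_t^\top,\qquad v_{k+2}:=0,\qquad b:=v_1 .
\]
Fix $v_1$ in advance.
When the method asks for $Gx_t$ and $G^\top y_t$, choose $w_t\perp x_1,\dots,x_t$ and $v_{t+1}\perp y_1,\dots,y_t$.
At the end, choose $w_{k+1}\perp x_1,\dots,x_k,\hat x$.
The answers in round $t$ involve only vectors already chosen, so they are consistent with the final $G$.

The point $x^\star:=\sum_tw_t$ satisfies $Gx^\star=b$ and has norm $\sqrt{k+1}$.
Since $\hat x\perp w_{k+1}$, we have $\ip{\sum_tv_t,\,G\hat x-b}=-1$.
Thus $F(\hat x)\ge1/\sqrt{k+1}=R_0/(k+1)$.
Let $\Theta$ equal $2/d$ on the blocks $(t,t)$ and $(t+1,t)$, and zero elsewhere.
Then $|G|\le\Theta$, $\norm{G}\le2$ and $\norm{\Theta}\le4$.
Hence $\norm{A}\le8$, which proves (a).

(b) and (c) Take $G$ and $b$ from Lemma~\ref{le:gauss}.
The number $1/\norm{G^{-1}b}$ is the distance from the first row of $G$ to the span of the other rows.
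It is distributed as the absolute value of a standard Gaussian variable.
So $R_0\le20$ except with probability $0.04$.
Standard Gaussian tail bounds give $\norm{G}\le3\sqrt d$ and $\norm{G}_{\max}\le3\sqrt{\ln d}$, except with probability $e^{-d/2}+2d^{-5/2}<0.01$.

With probability at least $3/4$, all these bounds hold, $F^\star=0$, and $F(\hat x)\ge1/(20\sqrt d)$.
By averaging, some fixed $G$ satisfying the bounds causes this error with probability at least $3/4$.
For (c), note that $\nabs{G}\le\norm{G}_F\le3d$, and rescale $G$ by $\min\{\alpha/(3\sqrt d),\beta/(3d)\}$.
For (b), use \eqref{eq:lift} with $\Theta:=3\sqrt{\ln d}\,\one\one^\top$, for which $\norm{A}=\Oc(d\sqrt{\ln d})$.
\end{proof}

\appendix
\section{Appendix: Proofs of the technical lemmas}

\subsection{The proof of Lemma~\ref{le:balance}: Balancing}\label{ap:balance}
Let $v\ge0$, and let $\zeta$ have independent standard Cauchy entries.
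The $i$-th entry of $\Ab\,\mathrm{diag}(v)\zeta$ is distributed as $(|\Ab|v)_i$ times a standard Cauchy variable \cite{Ind06}.
The absolute value of such a variable is below $1/2$ with probability less than $0.3$, and above $2$ with the same probability.
Let $v^+$ be the entrywise median of the absolute values of $8\ell+1$ independent products.
By Hoeffding's inequality,
\begin{equation}\label{eq:cauchy}
\tfrac12|\Ab|v\le v^+\le2|\Ab|v
\end{equation}
except with probability $2Ne^{-\ell/2}$.
Put $v^0:=\one$ and $v^{t+1}:=(v^t)^+$ for $t<\ell$.
By \eqref{eq:ell}, all $\ell$ steps succeed with probability at least $1-\delta/2$.

Write $\beta:=\nabs{A}=\norm{\,|\Ab|\,}$.
Then $\norm{v^t}\le(2\beta)^t\sqrt N$.
The symmetric matrix $|\Ab|$ has a nonnegative unit eigenvector $\pi$ with eigenvalue $\beta$, so
\[
\norm{v^\ell}\ge\ip{\pi,v^\ell}\ge(\beta/2)^\ell\ip{\pi,\one}\ge(\beta/2)^\ell .
\]
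Hence $\theta:=8\norm{v^\ell}^{1/\ell}$ lies in $[4\beta,24\beta]$, and $\norm{\theta^{-t}v^t}\le2^{-t}\sqrt N$.
The vector $w:=\sum_{t=0}^\ell\theta^{-t}v^t$ satisfies $w\ge\one$, $\norm{w}\le2\sqrt N$, and
\[
|\Ab|w\le2\theta(w-\one)+\beta2^{-\ell}\sqrt N\,\one\le2\theta w .
\]

Let $d_i:=\lceil w_i^2\rceil\le2w_i^2$, so that $m:=\sum_id_i\le5N$.
Let the $i$-th column of $V$ have $d_i$ entries equal to $d_i^{-1/2}$, with disjoint supports for different columns.
Then $V^\top V=I$.
A row of $V\Ab V^\top$ that belongs to index $i$ has $\ell_1$-norm
\[
\sum_j|\Ab_{ij}|\sqrt{d_j/d_i}\le\sqrt2\,(|\Ab|w)_i/w_i\le3\theta .
\]
The matrix is symmetric, so $\bar\beta:=3\theta$ has the stated properties. \qed

\subsection{The proof of Lemma~\ref{le:peel}: Peeling}\label{ap:peel}
Let $J_a$ be the set of indices retained by all of $P_0,\dots,P_{a-1}$.
It contains each index independently with probability $2^{-a}$.
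For fixed $i$ and $1\le a<\ell$, the sum
\[
\Sigma_{i,a}:=\sum_{j\in J_a}\min\{|Y_{ij}|,\ 2^{1-a}r/K\}
\]
has mean at most $2^{-a}r$, and its terms are at most $2^{1-a}r/K$.
By Chernoff's inequality, $\Sigma_{i,a}\le2^{1-a}r$ except with probability $e^{-K/6}\le e^{-\ell/2}$.
Also, $J_\ell$ is empty except with probability $m2^{-\ell}$, and then $Y_\ell=0$.

We argue by induction on $a$.
For $a=0$, statement (b) and the inequality in (a) are immediate.
For $a\ge1$, statements (a) and (c) at the earlier levels show that $Y_a$ vanishes outside the columns $J_a$, and that
\[
|(Y_a)_{ij}|\le2^{a/2}\min\{|Y_{ij}|,\ 2^{1-a}r/K\}.
\]
Together with the bound on $\Sigma_{i,a}$, this gives (b) and the inequality in (a).

Now condition on a matrix $Y_a$ that satisfies (b).
For one map $h$, the error in the estimate of $(Y_a)_{ij}$ has expected absolute value at most $2^{1-a/2}r/(16K)=t_a/8$.
It therefore exceeds $t_a/2$ with probability at most $1/4$.
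By Hoeffding's inequality, $|\hat y_{ij}-(Y_a)_{ij}|\le t_a/2$ except with probability $e^{-(4\ell+1)/8}\le e^{-\ell/2}$.
In that case $(H_a)_{ij}$ lies between $0$ and $(Y_a)_{ij}$, at distance at most $t_a$ from the latter.
This gives (c) and the equality in (a).

The total failure probability is at most $(\ell m^2+\ell m+m)e^{-\ell/2}\le3\ell m^2e^{-\ell/2}$. \qed

\subsection{The proof of Lemma~\ref{le:half}: Halving}\label{ap:half}
We use \cite[Theorem 4.1]{Tro12}.
For fixed symmetric $d\times d$ matrices $C_j$, independent uniform signs $\xi_j$ and $t\ge0$, it states that
\[
\Pr\Big\{\lambda_{\max}\Big(\sum_j\xi_jC_j\Big)\ge t\Big\}\le d\exp\Big(-\frac{t^2}{2\norm{\sum_jC_j^2}}\Big).
\]
Put $\lambda:=\nu\ell^3$, $\Gamma_0:=XX^\top+\lambda I$ and $\Gamma:=XP^2X^\top+\lambda I$.
Let $y_j$ be the columns of $\Gamma_0^{-1/2}X$.
Then $\norm{y_j}^2\le\ell^{-3}$ and $\sum_jy_jy_j^\top\preceq I$, so $\norm{\sum_j(y_jy_j^\top)^2}\le\ell^{-3}$.
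Writing $P_{jj}^2=1-\xi_j$, we have
\[
\Gamma_0^{-1/2}\Gamma\,\Gamma_0^{-1/2}=I-\sum_j\xi_jy_jy_j^\top .
\]
With $t=1/\ell$, we get $\Gamma\succeq(1-1/\ell)\Gamma_0$ except with probability $de^{-\ell/2}$.
On this event $\norm{\Gamma^{-1/2}X}\le\rho$.
We always have $\norm{PX^\top\Gamma^{-1/2}}\le1$ and $\norm{\lambda\Gamma^{-1/2}}\le\sqrt\lambda$.
Both claims now follow from $W=PX^\top\Gamma^{-1}X$ and $X-XPW=\lambda\Gamma^{-1}X$. \qed

\subsection{The proof of Lemma~\ref{le:range}: A known spanning matrix}\label{ap:range}
Apply Lemma~\ref{le:peel} with $c=2/r$.
The squared Euclidean norm of a vector is at most the product of its $\ell_1$- and $\ell_\infty$-norms.
So the rows of $H_a$ have squared norms at most
\[
2^{1-a/2}r\cdot2^{a/2}\norm{Y}_{\max}\le2/K,
\]
which proves the claim on the rows of $S$.
Likewise, the columns of $T_a$ have squared norms at most $2^{a/2}c\,t_a=2/K$.

The matrix $T_a$ is determined before $P_a$ is drawn.
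Whenever it satisfies this bound, Lemma~\ref{le:half} applies conditionally to $W_a:=W(T_a,P_a,2/K)$.
These $\ell$ applications add at most $\ell me^{-\ell/2}$ to the failure probability.
Let $Z$ be the vertical stack of the matrices $Z_0,\dots,Z_{\ell-1}$ in \eqref{eq:tele}.
Since $\norm{Z_a}\le\rho^a\le2$, we have $\norm{Z}\le2\sqrt\ell$.
By \eqref{eq:tele},
\[
\norm{Y-SZ}\le\sum_{a<\ell}\rho^{a+1}\sqrt{2\ell^3/K}\le2\tau. \qquad\qed
\]

\subsection{The proof of Lemma~\ref{le:gap}: The correction loop}\label{ap:gap}
We may take $\omega=1$.
We use the identity
\begin{equation}\label{eq:four}
2\ip{z-z^+,w-y}=\norm{z-y}^2-\norm{z^+-y}^2+\norm{z^+-w}^2-\norm{z-w}^2 .
\end{equation}
Let $e^t$ be the vector on the left of \eqref{eq:test}, for $(w,\xi)=(w^t,\xi^t)$.
Then
\[
2\sigma(w^t-z^{t+1})=e^t+Q_E(w^t-z^t).
\]
As $\norm{E}\le\sigma$, this gives $\norm{w^t-z^{t+1}}\le\norm{w^t-z^t}$.
Write $w^t=(w^t_x,w^t_u)$ and $z=(x,u)$.
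The subgradient inequality, the skew symmetry of $Q_A$, and \eqref{eq:four} give
\[
\Lc(w_x^t,u)-\Lc(x,w_u^t)\le\ip{\xi^t+Q_Aw^t,w^t-z}\le\sigma\big(\norm{z^t-z}^2-\norm{z^{t+1}-z}^2\big).
\]
The left side is convex in $w^t$, so averaging over $t$ proves \eqref{eq:gap}.

To find $(w^t,\xi^t)$ we use Tseng's method \cite{Tse00}.
Put $\mu:=2\sigma$, $h:=1/(2\norm{M}+6\sigma)$, and
\[
\mathcal{S}(w):=\partial\Psi(w)+Q_Ez^t+\mu(w-z^t).
\]
The operator $\mathcal S+Q_M$ is maximal monotone and $\mu$-strongly monotone, so it has a unique zero $w^\star$.
Starting from $p_0:=z^t$, iterate
\[
y_j:=(I+h\mathcal S)^{-1}(p_j-hQ_Mp_j),\qquad p_{j+1}:=y_j-hQ_M(y_j-p_j).
\]
The first step is a proximal step on $\Psi$.
The vector $e_j:=(p_j-p_{j+1})/h$ belongs to $(\mathcal S+Q_M)(y_j)$.
It is thus the vector in \eqref{eq:test} for $w=y_j$ and a known $\xi\in\partial\Psi(y_j)$.

Let $d_j:=\norm{p_j-w^\star}$.
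Since $\norm{p_{j+1}-y_j}\le\frac12\norm{p_j-y_j}$, strong monotonicity and \eqref{eq:four} give
\[
2h\mu\norm{y_j-w^\star}^2+\tfrac34\norm{p_j-y_j}^2\le d_j^2-d_{j+1}^2 .
\]
As $h\mu\le1/3$, it follows that
\[
d_{j+1}^2\le(1-h\mu)d_j^2,\qquad\norm{y_j-w^\star}\le3d_j,\qquad\norm{e_j}\le2d_j/h .
\]
Hence $\norm{y_j-z^t}\ge d_0-3d_j$, and \eqref{eq:test} holds as soon as $d_j\le h\mu d_0/7$.
By \eqref{eq:model}, $1/(h\mu)=3+\norm{M}/\sigma\le4+1/s$.
So $\Oc(s^{-1}\ln(2/s))$ steps suffice. \qed

\subsection{The proof of Lemma~\ref{le:gauss}: The Gaussian instance}\label{ap:gauss}
We compare $G$ with a $(d+1)\times d$ Gaussian matrix, for which the system has no solution.
Let the method also ask for $G\hat x$, so that its residual is determined by the transcript.
Call products with $G$ \emph{right} queries, and products with $G^\top$ \emph{left} queries.
By linearity, we may assume that the queries on each side are orthonormal.

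At any time, let $\mathcal V$ and $\mathcal Y$ be the spans of the past right and left queries.
Let $\mathcal Z$ be the span of $b$, $\mathcal Y$, and the answers to the past right queries.
Then $\dim\mathcal Z\le2k+2\le d/2$.
Given the transcript, the compression of $G$ to $\mathcal Y^\perp\times\mathcal V^\perp$ is a standard Gaussian matrix.
This follows by induction, since each query reveals one row or column of that compression in suitable orthonormal bases.
The answers therefore have the following conditional laws.
\begin{itemize}
\item The answer to a left query has a component in $\mathcal V$ determined by the transcript, and a standard Gaussian component in $\mathcal V^\perp$.
\item The answer to a right query has a component in $\mathcal Y$ determined by the transcript, a standard Gaussian component in $\mathcal Z\cap\mathcal Y^\perp$, and a component $\chi w$ in $\mathcal Z^\perp$.
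Here $w$ is a uniform unit vector, $\chi^2$ is chi-squared with $j:=d-\dim\mathcal Z$ degrees of freedom, and the random parts are independent.
\end{itemize}

Define a modified experiment in which each $\chi^2$ has $j+1$ degrees of freedom and all else is unchanged.
With $a:=j/2$ and $\psi:=(\ln\Gamma)'$, the relative entropy of the first chi-squared law with respect to the second is
\[
\ln\Gamma(a+\tfrac12)-\ln\Gamma(a)-\tfrac12\psi(a)\le\tfrac18\psi'(a)\le\frac1{4a}\le\frac1d .
\]
There are at most $k+1$ right queries.
By the chain rule and Pinsker's inequality, the two transcript laws differ in total variation by at most $\sqrt{(k+1)/(2d)}=0.1$.

The modified experiment can be realized with a standard Gaussian matrix $G^+\in\R^{(d+1)\times d}$.
We maintain a linear isometry $\Phi:\mathcal Z\to\R^{d+1}$ that maps $b$ to the first coordinate vector $b^+$.
For a left query $y$, extend $\Phi$ isometrically to $\mathcal Z+\R y$ by a fixed rule, and answer $(G^+)^\top\Phi y$.
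For a right query $v$, write
\[
G^+v=\Phi y+\chi w^+,\qquad y\in\mathcal Z,\quad\chi\ge0,\quad w^+\perp\Phi\mathcal Z,\quad\norm{w^+}=1 .
\]
Draw a uniform unit vector $w\in\mathcal Z^\perp$, answer $y+\chi w$, and set $\Phi w:=w^+$.
The conditioning argument above, applied to $G^+$, shows that these answers have exactly the modified laws.

In this realization the final residual equals $\norm{G^+\hat x-b^+}$.
It is at least $|\ip{y^\star,b^+}|$, where $y^\star$ is a unit normal to the range of $G^+$.
Up to sign, $y^\star$ is uniform on the unit sphere of $\R^{d+1}$, and a coordinate of such a vector has density at most $\sqrt{d/(2\pi)}$.
So the residual is below $1/(20\sqrt d)$ with probability at most $0.05$.
In the original experiment, this probability is at most $0.05+0.1$. \qed

\end{document}
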